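\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathscr D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sT}{\mathsf T}
\newcommand{\oM}{\overline M}
\newcommand{\hM}{\widehat M}
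\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{\Large Quantum cohomology rings, Frobenius congruences\\
and the lifting problem for mirror isomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Mirror symmetry for a Fano manifold can be stated as an isomorphism of
rings or, more strongly, as an isomorphism of differential systems. We prove, for
arbitrary Fano manifolds, that a ring isomorphism lifts to the differential systems
as soon as it respects the natural filtrations and lifts formally. The formal
condition is automatic for semisimple quantum cohomology and tame mirrors. As an
application, if in addition the cohomology is generated by divisors, the critical
values of a family of log Calabi--Yau Landau--Ginzburg models decide whether its
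Gauss--Manin system is the quantum $\cD$-module.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper is about the passage from the classical to the quantum form of mirror
symmetry. Let $X$ be a Fano manifold, and let $W$ be a regular function on a smooth
variety $Y$ that is proposed as its mirror. The classical statement identifies the
small quantum cohomology ring of $X$ with the Jacobian ring of $W$. It concerns two
finite-dimensional algebras and can often be checked by comparing presentations. The
quantum statement identifies the quantum $\cD$-module of $X$ with the Gauss--Manin
system of the integrals $\int e^{W/z}\omega$. It includes an equality of Stokes data,
and it is the form of mirror symmetry that transports Hodge theory from $(Y,W)$ to
$X$, as envisaged in \cite{KKP}.

The second statement has been a separate problem, solved one class of varieties at a
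time. For toric manifolds the ring is due to Batyrev \cite{Bat} and the differential
system to Givental \cite{Giv}, with refinements in \cite{Iri,RS}. For homogeneous
spaces $G/P$ the ring isomorphism was established by Rietsch \cite{Rie}, building on
work of Peterson. The $\cD$-module statement was studied for Grassmannians by Marsh
and Rietsch \cite{MR}, and proved by Lam and Templier \cite{LT} in the minuscule case
and by Chow \cite{Chow} in general. For Schubert varieties, the ring isomorphism is
the subject of a recent programme \cite{LRY}. These $\cD$-module theorems rely on the
group acting on $X$. The general results known to us start from Floer theory
instead: from homological mirror symmetry in the Calabi--Yau case \cite{GPS}, or from
a monotone Lagrangian torus, whose potential computes the quantum period \cite{Tk}.

Our starting point is the paper of G\"orlach, Reichelt, Sevenheck, Steiner and Walther
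\cite{GRSSW}. Its motivating problem is $\cD$-module mirror symmetry, with Hodge
structures, beyond the toric case. It prepares the mirror side by showing that the
tautological systems of homogeneous spaces underlie mixed Hodge modules, and leaves
the comparison with the quantum $\cD$-module conjectural. We show that comparisons of
this kind reduce to their classical limits together with local information at the
critical points. No group action is needed, and no geometric relation between $X$ and
$(Y,W)$ is assumed.

Both sides of the comparison are objects of the following kind. Let $R=\Qb[q,z]$ be
graded by $\deg q=\deg z=1$.

\begin{dfn}\label{dfn:lattice}
A \textbf{lattice} is a finite free graded $R$-module $M$ with a $\Qb[z]$-linear
operator $\vartheta$ of degree one such that
$\vartheta(fs)=zq\partial_q(f)s+f\vartheta(s)$. Elements killed by $\vartheta$ are
\textbf{flat}. The \textbf{classical limit} of $M$ is $\oM=M/zM$, on which $\vartheta$
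acts $\Qb[q]$-linearly. We write $\hM$ for the $z$-adic completion of $M[q^{-1}]$,
taken degree by degree. A \textbf{morphism} $M\to M'$ is an $R$-linear map of degree
zero commuting with $\vartheta$, and a \textbf{formal morphism} is such a map
$\hM\to\hM'$.
\end{dfn}

Let $\bT=\Hom(H_2(X,\Z)/\mathrm{tors},\mathbb G_m)$ be the K\"ahler torus of $X$, and
fix $a\in\bT(\Qb)$. Let $\star$ be the small quantum product in which a curve class
$\beta$ has weight $a^\beta q^{c_1\cdot\beta}$. The \textbf{quantum lattice} is
\[
M_X=H^{\mathrm{ev}}(X,\Qb)\otimes R,\qquad \vartheta=zq\partial_q+c_1\star,
\]
with $H^{2d}$ in degree $d$. We write $QH_a(X)$ for the quantum ring at $q=1$.

A \textbf{Landau--Ginzburg model} of dimension $n$ consists of a smooth projective
$n$-fold $Z$ over $\Qb$, a simple normal crossing divisor $D$, and a non-constant
morphism $W\colon Z\to\mathbb P^1$ whose polar divisor $P$ is supported on $D$. We put
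$Y=Z\setminus D$. Every non-constant regular function on a smooth quasi-projective
variety over $\Qb$ arises in this way. Its lattice is
\begin{equation}\label{eq:K}
M_W=\mathbb H^n(Z,\cK),\qquad
\cK=\big(\cA[z]\otimes\Omega_Z^\bullet(\log D),\ zd+q\,dW\wedge\big),\qquad
\cA=\bigoplus_{l\ge0}q^l\cO_Z(lP),
\end{equation}
with $\vartheta=zq\partial_q+qW$ and with $\Omega^j_Z(\log D)$ in degree $n-j$. This is
the Gauss--Manin system of $e^{qW/z}$ together with its irregular Hodge filtration
\cite{Yu,ESY}.

We call the model \textbf{tame} if the section $dW$ of $\Omega^1_Z(\log D)$ has only
finitely many zeros on $Z\setminus P$, all lying in $Y$. For a tame model and a volume
form $\Omega$ on $Y$ we have $\oM_W/(q-1)=\Jac(W)\,\Omega$. Let $F_d$ be the image in
this space of the degree $d$ part of $\oM_W$. It contains the classes of all forms in
$H^0(Z,\Omega^n_Z(\log D)(dP))$.

\begin{thm}[Theorems \ref{thm:lift} and \ref{thm:ss}, Corollaries
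\ref{cor:ring}--\ref{cor:AA}]\label{thm:main}
Let $X$ be a Fano manifold of dimension $n$.
\begin{enumerate}
\item Let $M'$ be the lattice of a Landau--Ginzburg model or the quantum lattice of a
Fano manifold. A graded map $\oM_X\to\oM{}'$ is the classical limit of a morphism if
and only if it is the classical limit of a formal morphism.
\item Assume that $QH_a(X)$ is semisimple. Let $(Y,W)$ be a tame model of dimension $n$
with a volume form $\Omega$, and let $\iota\colon QH_a(X)\to\Jac(W)$ be an algebra
isomorphism with
\[
\iota(c_1)=W\qquad\text{and}\qquad \iota(H^{2d}(X))\,\Omega\subseteq F_d
\quad\text{for all }d.
\]
Then $\gamma\mapsto\iota(\gamma)\Omega$ lifts to a unique morphism $M_X\to M_W$, and
this is an isomorphism over $q\neq0$.
\item Assume that $H^{\mathrm{ev}}(X)$ is generated by divisors and that $QH_a(X)$ is
generically semisimple. Consider a family of tame $n$-dimensional models, \'etale over
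$\bT$, in which a volume form spans $H^0(\Omega^n_Z(\log D))$. If the critical points
are non-degenerate and the critical values are the eigenvalues of $c_1\star$, then the
Gauss--Manin system of the family is generically isomorphic to the quantum
$\cD$-module of $X$, after rescaling the volume form by a local analytic function of
the parameters.
\item Let $X'$ be a Fano manifold of dimension $n$, with a point of its K\"ahler torus.
If $QH_a(X)$ is semisimple, then every isomorphism of graded $\Qb[q]$-algebras
$\oM_X\to\oM_{X'}$ that preserves $c_1$ is independent of $q$ and identifies the
quantum connections.
\end{enumerate}
\end{thm}

In the situation of part 2, the quantum connection is therefore the localized Fourier
transform of a $\cD$-module underlying a mixed Hodge module, and its solutions are
exponential periods of $W$. The theorem does not construct mirrors. Tameness and the
condition on the filtrations have to be checked for a given candidate, and we do not
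do this for specific families here. The formal condition in part 1 cannot be omitted
(Example \ref{exa:cubic}), and the statement is false for general lattices (Example
\ref{exa:euler}).

The theorem concerns characteristic zero, but its proof is arithmetic and has three
parts. The first is an algebraization theorem for formal flat sections. It applies to
lattices that come from $E$-operators in the sense of Andr\'e \cite{And00} and that
carry, for large primes $p$, a Frobenius structure modulo $(p^k,q^{pk})$. The idea
that a connection of geometric nature is determined by its classical limit goes back
to Simpson's correspondence \cite{Sim}. It has arithmetic forms in \cite{LSZ} and in
the canonical quantization of Kontsevich and Dodd \cite{Kon,Dod}. We cannot use
Simpson's theorem, because a Hodge structure on the quantum connection is part of what
has to be proved.

The second part supplies the Frobenius congruence for $M_W$, by combining Dwork's
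splitting function with the method of Deligne and Illusie \cite{DI}.

The third part supplies it for $M_X$. Bai, Pomerleano and Seidel \cite{BPS} conjecture
that the quantum connection of every Fano manifold has an overconvergent Frobenius
structure, and prove this for toric varieties and Grassmannians. We need, and prove,
only a truncated version for large $p$, with unspecified constant term. It comes from
the integrality of $K$-theoretic Gromov--Witten invariants and the theorem of Givental
and Tonita \cite{GT}. A link between quantum $K$-theory and Frobenius structures
appears in examples in work of Smirnov \cite{Smi}. A different approach to quantum
connections modulo $p$ is developed in \cite{PS}.

\medskip
\emph{Outline:} Section \ref{sec:alg} deals with abstract lattices and contains the
algebraization theorem. Its two hypotheses are verified for Landau--Ginzburg models in
Section \ref{sec:LG} and for Fano manifolds in Section \ref{sec:Fano}. These two
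sections are independent of each other. Section \ref{sec:lift} deduces Theorem
\ref{thm:main}.

\medskip
\emph{Notations:} In a homogeneous basis $e_1,\dots,e_r$ of a lattice, with degrees
$d_1,\dots,d_r$, we write $\vartheta=zq\partial_q+A(q,z)$ and
$\nabla=q\partial_q+A(q,1)$. The part of degree $m$ is $M_m$. We write $v_p$ for the
$p$-adic valuation. Once a prime $p$ and an integer $k\geq1$ are fixed, we put
\[
y=q^p/(p-1)!,\qquad \Lambda=\Z_p[q]/(p^k,q^{pk}).
\]

\section{Algebraization of formal flat sections}\label{sec:alg}

In this section we isolate two arithmetic properties of a lattice and show that
together they force the classical limits of formal and of polynomial flat sections to
agree.

\subsection{Two arithmetic conditions}

Call a series $\sum_{\kappa\gg-\infty}f_\kappa q^{-\kappa}$ with coefficients in a
number field \textbf{arithmetic} if there are positive integers $\delta_N=e^{O(N)}$
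such that $\delta_Nf_\kappa/\kappa!$ is an algebraic integer for $0\le\kappa\le N$.
The binomial coefficients $\binom\kappa i$ with $\kappa\le N$ divide
$\lcm(1,\dots,N)=e^{O(N)}$. Hence arithmetic series form a $\Qb[q^{\pm1}]$-algebra.

\begin{dfn}
We consider the following conditions on a lattice $M$.
\begin{enumerate}
\item[(E)] There is an invertible matrix $\Theta$ such that $\Theta$ and $\Theta^{-1}$
have arithmetic entries and
\[
\nabla\circ\Theta=\Theta\circ\nabla_0,\qquad \nabla_0=q\partial_q+qU+B.
\]
Here $U$ and $B$ are commuting constant matrices, $U$ is diagonal, and $B$ has
rational eigenvalues.
\item[(F)] There are a number field $K$, over which $A$ is defined, and a constant $c$
with the following property. For every $k>c$, every sufficiently large prime $p$ that
splits completely in $K$, and every embedding $K\subset\Q_p$, there is a matrix $\Phi$
over $\Lambda$ such that
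\begin{equation}\label{eq:F}
q\partial_q\Phi+A(q,1)\,\Phi=\Phi\,A(y,p),
\end{equation}
and such that the kernel of $\Phi$ on $(\Lambda/p)^r$ is killed by $q^{cp}$.
\end{enumerate}
\end{dfn}

The last requirement says that the elementary divisors of $\Phi$ modulo $p$ divide
$q^{cp}$. Both conditions pass to tensor products. Condition (E) passes to duals, and
so does (F) if the matrices $\Phi$ are invertible.

To check (E) we use Andr\'e's theory. An $E$-operator is the Fourier transform of a
$G$-operator. We need three facts from \cite[\S4.1, Th\'eor\`emes 4.2 and 4.3]{And00}.
Finitely many $E$-operators have a common left multiple that is an $E$-operator. Every
polynomial in $\log q$ whose coefficients are $E$-functions is killed by an
$E$-operator. The formal solutions of an $E$-operator at infinity are linear
combinations of expressions $f\,q^\alpha(\log q)^je^{uq}$ with $f$ arithmetic,
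$\alpha\in\Q$ and $u\in\Qb$.

\begin{lem}\label{lem:E}
If each $e_j$ is killed by an $E$-operator in the connection $M[q^{-1}]/(z-1)$, then
$M$ satisfies (E).
\end{lem}

\begin{proof}
The entries of a formal fundamental matrix of the dual connection are solutions of one
$E$-operator, so they have the shape just described. By the Hukuhara--Levelt--Turrittin
theorem we may take this matrix in the form $\Theta q^{-B}e^{-qU}$, with $U,B$ as in
(E) and $B$ in Jordan form. The terms free of logarithms show that $\Theta$ has
arithmetic entries. Since $\tr A$ is a linear form in $q$ and $z$, the equation
satisfied by $\det\Theta$ shows that it is a monomial. Hence $\Theta^{-1}$ has
arithmetic entries as well. So $M^\vee$ satisfies (E), and therefore $M$ does.
\end{proof}

\subsection{The algebraization theorem}

\begin{thm}\label{thm:alg}
Let $M$ satisfy \textup{(E)} and \textup{(F)}. If $\sigma\in\oM_m$ is the classical
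limit of a flat element of $\hM_m$, then it is the classical limit of a flat element
of $M_m$.
\end{thm}

\begin{proof}
Let $\Pi_m\subseteq\oM_m$ be the space of all $\sigma$ as in the hypothesis, and let
$\Pi=\bigoplus_m\Pi_m\subseteq\oM=\Qb[q]^r$. Let $\cV$ be the kernel of $\nabla$ on
$\Qb[q]^r$. After setting $z=1$, the flat elements of the spaces $M_m$ form an
exhaustive increasing filtration of $\cV$, and the classical limit embeds its $m$-th
graded piece in $\Pi_m$. The same argument for $\hM$ gives $\dim\Pi\le r$. It therefore
suffices to prove
\begin{equation}\label{eq:goal}
\dim\cV\ge\dim\Pi .
\end{equation}
Fix a homogeneous basis $\sigma_1,\dots,\sigma_\ell$ of $\Pi$ and flat formal lifts of
its elements. Enlarge $K$ so that these lifts and $\Theta,U,B$ are defined over it.
Below, $O(1)$ denotes a quantity bounded independently of $k$ and $p$, provided that
$p$ is large in terms of $k$.

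\emph{Step 1: choice of primes.} Choose one sequence $\delta_N$ for all entries of
$\Theta^{\pm1}$. Let $k_0$ be a large constant, to be specified in Steps 3 and 4. For
$k_1>k_0$, Chebotarev's theorem shows that the sum of $(\log p)/p$ over the completely
split primes in $[N/k_1,N/k_0]$ tends to a fixed positive multiple of $\log(k_1/k_0)$
as $N\to\infty$. On the other hand $\sum_pv_p(\delta_N)\log p=O(N)$. We may thus fix
$k_1$ such that, for every large $N$, one of these primes satisfies
$v_p(\delta_N)\le N/(16p)$. Put $k=\lfloor N/p\rfloor$. Then $k_0\le k\le k_1$, while
$p$ is as large as we wish.

On Laurent polynomials over $\Q_p$, and on vectors and matrices of such, we use the
valuation
\[
v\Big(\sum c_iq^i\Big)=\min_i\Big(v_p(c_i)+\frac i{2p}\Big).
\]
Let $\Theta_\pm$ be the sum of the terms $q^{-\kappa}$ of $\Theta^{\pm1}$ with
$\kappa\le kp$. Since $v_p(\kappa!)\ge\kappa/p-1$, the term of index $\kappa$ has
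valuation at least $\kappa/(2p)-k/16-O(1)$. In $\Theta_+\Theta_--1$ and in
$\nabla_0\Theta_--\Theta_-\nabla$ only terms of index at least $kp-O(1)$ survive.
Hence
\begin{equation}\label{eq:trunc}
\begin{gathered}
v(\Theta_\pm)\ge-\tfrac k{16}-O(1),\qquad
v(\Theta_+\Theta_--1)\ge\tfrac{3k}8-O(1),\\
v(\nabla_0\Theta_--\Theta_-\nabla)\ge\tfrac{7k}{16}-O(1).
\end{gathered}
\end{equation}

\emph{Step 2: approximate solutions.} Let $s=\sum_{\nu\ge0}z^\nu s_\nu(q)\in\hM_m$ be
one of the chosen lifts, with $s_0=\sigma$. The $i$-th entry of $s_\nu$ is a scalar
multiple of $q^{m-\nu-d_i}$, and these scalars are $p$-integral for $\nu\le k_1$. Lift
$\Phi$ to a matrix over $\Z_p[q]$ of degree less than $pk$, and put
\[
s^\flat=\sum_{\nu<k}p^\nu s_\nu(y),\qquad f=\Phi s^\flat\in\Z_p[q^{\pm1}]^r .
\]
The substitution $(q,z)\mapsto(y,p)$ turns $\vartheta$ into $q\partial_q+A(y,p)$, and
it turns $z/q$ into an element of valuation $1/2$. The element
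$\vartheta(\sum_{\nu<k}z^\nu s_\nu)$ is homogeneous of degree $m+1$ and divisible by
$z^k$. Elements of the ideal $(p^k,q^{pk})$ have valuation at least $k/2$. So
\eqref{eq:F} gives
\begin{equation}\label{eq:approx}
v(f)\ge-O(1),\qquad v(\nabla f)\ge\tfrac k2-O(1).
\end{equation}
Moreover, $f$ is congruent modulo $p$ to $\Phi\sigma(y)$. This vector has no negative
powers of $q$, and $\nabla$ kills it modulo $(p,q^{pk})$.

\emph{Step 3: comparison with the normal form.} Put $g=\Theta_-f$ and
$\varepsilon=\nabla_0g$. By \eqref{eq:trunc} and \eqref{eq:approx} we have
$v(\varepsilon)\ge7k/16-O(1)$. In the eigenspace of $U$ with eigenvalue $u$, the
coefficients of $q^i$ satisfy
\[
(i+B)g_i+ug_{i-1}=\varepsilon_i .
\]
Suppose $u\ne0$. Then $u$ is a $p$-adic unit. As $g$ is a Laurent polynomial,
\[
g_i=\sum_{j\ge0}(-1)^ju^{-j-1}(i+1+B)\cdots(i+j+B)\,\varepsilon_{i+j+1}.
\]
The Jordan decomposition of $B$ shows that the product of these $j$ factors has
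$v_p\ge\lfloor j/p\rfloor-r$. This outweighs the loss $(j+1)/(2p)$ caused by the shift
of the index. So this component of $g$ has valuation at least $v(\varepsilon)-O(1)$.

Suppose $u=0$. Only exponents $i=O(kp)$ occur in $g$. For these we have
$v_p((i+B)^{-1})\ge-r$, unless $-i$ is an eigenvalue of $B$.

Thus $g=g'+g''$, where $g'$ involves only exponents from a fixed finite set and
$v(g'')\ge7k/16-O(1)$. Using \eqref{eq:trunc} again, we get
\[
v(f-\Theta_+g')\ge\tfrac{3k}8-O(1).
\]
The degree of $\Theta_+g'$ is bounded by a constant $i_0\geq0$. For $i_0<i\le kp/2$,
the coefficient of $q^i$ in $f$ therefore has $v_p\ge k/8-O(1)$. This is positive if
$k_0$ is large.

\emph{Step 4: counting.} By Step 3, $\Phi\sigma_j(y)$ is congruent modulo
$(p,q^{\lfloor kp/2\rfloor})$ to a vector $\bar f_j\in\F_p[q]^r$ of degree at most
$i_0$. The vector $\nabla\bar f_j$ has bounded degree and is divisible by
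$q^{\lfloor kp/2\rfloor}$, so it vanishes.

The $\sigma_j$ remain linearly independent modulo $p$. If $\sigma$ is a non-trivial
$\F_p$-linear combination of them, then $\sigma(y)$ vanishes at $q=0$ to order at most
$O(1)p$. By the condition on the kernel in (F), the same holds for $\Phi\sigma(y)$.
For large $k_0$ this order is less than $\lfloor kp/2\rfloor$, so the $\bar f_j$ are
linearly independent.

The restriction of $\nabla$ to polynomial vectors of degree at most $i_0$ is a fixed
matrix over $K$. We have shown that its kernel has dimension at least $\ell$ modulo
infinitely many primes. The same then holds over $K$, which proves \eqref{eq:goal}.
\end{proof}

\begin{exa}\label{exa:euler}
Let $e_1,e_2$ have degree zero, with $\vartheta e_1=ze_2$ and $\vartheta e_2=qe_2$.
The only flat formal lift of $e_1$ is $e_1-\sum_{j\ge0}j!\,(z/q)^{j+1}e_2$, which
diverges. This lattice satisfies (E). So it is condition (F) that rules out Stokes
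phenomena of this kind.
\end{exa}

\section{Frobenius congruences for Landau--Ginzburg models}\label{sec:LG}

We now verify (E) and (F) for $M_W$. Tameness is not assumed in this section. We call
$l$ the \textbf{weight} of the summand $q^l\cO_Z(lP)$ of $\cA$, and we put $w=qW$.

\begin{lem}\label{lem:free}
All modules $\mathbb H^i(Z,\cK)$ are finite and free over $R$. The same holds after
spreading out over a suitable ring of $S$-integers. The lattice $M_W$ satisfies (E).
\end{lem}

\begin{proof}
The sheaf $\cA$ is flat over $\Qb[q]$. The complex $\cK/(q,z)$ is the direct sum of the
graded pieces of Yu's filtration with integer indices. The pieces of degree greater
than $n$ are Koszul complexes of the form $d\log W$, which vanishes nowhere on $P$, so
they are acyclic. Hence $R\Gamma(Z,\cK)$ has a minimal graded free model of finite
total rank $\dim\mathbb H^\bullet(Z,\cK/(q,z))$.

By \cite[Theorem 1.2.2]{ESY}, the spectral sequence of Yu's filtration degenerates at
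$E_1$. So this rank equals $\dim H^\bullet_{\mathrm{dR}}(Y,d+q_0\,dW)$ for every
$q_0\neq0$. The differentials of the minimal model thus vanish at all points
$(q_0,1)$, and being homogeneous they are zero. After inverting finitely many primes,
the finitely many non-acyclic pieces have free cohomology, and the same model works
integrally.

Finally, $M_W[q^{-1}]/(z-1)$ is the localized Fourier transform of
$\mathcal H^0W_+\cO_Y$. The latter is generically a Gauss--Manin connection, so its
elements are killed by $G$-operators \cite[Appendix to Chapter V]{And89}. Now apply
Lemma \ref{lem:E}.
\end{proof}

\begin{prop}\label{prop:FLG}
The lattice $M_W$ satisfies (F).
\end{prop}

\begin{proof}
Fix a finite affine cover $\{U_i\}$ of $Z$ with \'etale coordinates adapted to $D$,
and spread everything out. Fix $k$, let $p$ be a large split prime, and work over
$\Z_p$. Let $\cS$ and $\cT$ be the base changes of $\cK$ to $\Lambda$ along
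$(q,z)\mapsto(y,p)$ and $(q,z)\mapsto(q,1)$. By Lemma \ref{lem:free}, their $n$-th
hypercohomology is $\Lambda^r$, with the connections $q\partial_q+A(y,p)$ and $\nabla$
respectively, and it is compatible with reduction modulo $p$. Let
$\cT_{\ge N}\subseteq\cT$ be the subcomplex of weight at least $N$. It is stable under
the connection, and it is supported on $P$ if $N\ge pk$.

\emph{Step 1: high weights can be discarded.} Near $P$ we have $\cA=\cO[w]$ and
$q=W^{-1}w$. For a logarithmic vector field $\xi$, the operator
$\nabla_\xi=\mathrm{Lie}_\xi+q\,\xi(W)$ on $\cT$ is null-homotopic via contraction
with $\xi$. Locally choose $\xi$ with $\xi(W)=W$, and a logarithmic vector field
$\eta$ that lifts $\xi^p$ modulo $p$. By Jacobson's formula,
\begin{equation}\label{eq:pcurv}
\psi:=\nabla_\xi^p-\nabla_\eta\equiv w^p\pmod p .
\end{equation}
The operator $\psi$ is null-homotopic, and neither it nor the homotopy lowers weights.

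We can identify $\cT_{\ge pk}$ with the part of $\cT[w^{-1}]$ of weight at least $pk$.
On $\cT[w^{-1}]$ the operator $\psi$ is invertible by \eqref{eq:pcurv}, and its
inverse lowers weights by at most $pk$. Hence $\cT_{\ge N+pk}\to\cT_{\ge N}$ is zero on
cohomology sheaves for $N\ge pk$. A composite of $n+1$ such maps is zero on
hypercohomology.

Take $N=(n+2)pk$ and $N'=(2n+3)pk<p^2$. The long exact sequences now show that
\begin{equation}\label{eq:inj}
\mathbb H^n(\cT)\longrightarrow\mathbb H^n(\cT/\cT_{\ge N})
\end{equation}
is injective, and that its image contains the image of $\mathbb H^n(\cT/\cT_{\ge N'})$.

\emph{Step 2: local Frobenius maps.} Let $\varphi$ be a local logarithmic lift of
Frobenius. Consider
\[
E_\varphi=\exp\Big(-w+\frac{w^p}{p!}\Big)\,
\exp\Big(q^p\,\frac{\varphi^*W-W^p}{p!}\Big).
\]
Both factors are integral in weights less than $p^2$. For the first this follows from
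the integrality of the Artin--Hasse series and from $(p-1)!\equiv-1\bmod p$. Define a
$\Lambda$-linear map $\Phi_\varphi\colon\cS\to\cT/\cT_{\ge N'}$ by sending the class
of $q^l\omega\in\cK$, where $\omega\in\Omega^j(\log D)(lP)$, to
\[
E_\varphi\;y^l\;p^{-j}\varphi^*\omega .
\]
It depends only on $\varphi$ modulo $p^{k+1}$. The identities
\[
(d+q\,dW)E_\varphi=E_\varphi\Big(d+\frac yp\,d\varphi^*W\Big),\qquad
(q\partial_q+w)E_\varphi=E_\varphi\,(q\partial_q+y\,\varphi^*W)
\]
show that it commutes with the differentials and with the connections.

\emph{Step 3: gluing.} For a non-empty set $I$ of indices, let $U_I=\bigcap_{i\in I}U_i$
and let $\Delta_I$ be the algebraic simplex $\sum_{i\in I}t_i=1$. By induction on
$|I|$, choose families $\varphi_I\colon U_I\times\Delta_I\to U_I$ of logarithmic
Frobenius lifts modulo $p^{k+1}$ that are compatible with restriction to faces. This
is possible for two reasons. In the coordinates of one chart, a lift is given by
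arbitrary functions $u_j$, through $x_j\mapsto x_j^p(1+pu_j)$ or
$x_j\mapsto x_j^p+pu_j$. And compatible polynomials on the faces of a simplex extend
to the simplex.

A change of chart involves Taylor expansions of order at most $k$. The degrees of the
$\varphi_I$ in the variables $t_i$ can therefore be bounded independently of $p$. Step
2 applies to $\varphi_I$, with the total differential of $U_I\times\Delta_I$. The
values of $\Phi_{\varphi_I}$ also have bounded degree in the $t_i$, because $N'/p$ is
bounded.

Let $\omega_J$ be Whitney's elementary form for the face $J$. Send a \v Cech cochain
$(s_J)$ of $\cS$ to the cochain
\[
I\longmapsto\int_{\Delta_I}\ \sum_{J\subseteq I}\omega_J\wedge\Phi_{\varphi_I}(s_J).
\]
The integrals have bounded denominators, so they are defined for large $p$. By Stokes'
formula we obtain a map between the \v Cech resolutions of $\cS$ and of
$\cT/\cT_{\ge N'}$. It commutes with the connections, and over $U_i$ it agrees with
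$\Phi_{\varphi_i}$ on cohomology sheaves. By Step 1, the induced map
$\mathbb H^n(\cS)\to\mathbb H^n(\cT/\cT_{\ge N})$ factors uniquely through
\eqref{eq:inj}. This gives a matrix $\Phi$ satisfying \eqref{eq:F}.

\emph{Step 4: the kernel.} Reduce the map $\cS\to\cT/\cT_{\ge N}$ modulo $p$. On
$Z\setminus P$ both complexes are flat over $\Lambda/p$, and modulo $q$ the map induces
the inverse Cartier isomorphism. So it is a quasi-isomorphism there.

Near $P$, the cohomology sheaves of the target are killed by $q^p=W^{-p}w^p$, by
\eqref{eq:pcurv}. The source is the Koszul complex of $w\,d\log W$. Its cohomology
sheaves are killed by the element $W^{-1}w$ of $\cA$, which acts on $\cS$ as $y$. Hence
the cohomology sheaves of the cone are killed by $q^{2p}$, and its hypercohomology is
killed by $q^{2(n+2)p}$. So is the kernel of $\Phi$ modulo $p$.
\end{proof}

\section{Frobenius congruences for Fano manifolds}\label{sec:Fano}

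The aim of this section is to prove (E) and (F) for the quantum lattice of a Fano
manifold $X$ of dimension $n$. Both are obtained from the fact that $K$-theoretic
Gromov--Witten invariants are integers.

\subsection{The two fundamental solutions}

Put $|\beta|=c_1\cdot\beta$. Every non-zero effective class has $|\beta|>0$, and only
finitely many effective classes have a given degree. Fix a homogeneous basis $e_i$ of
$H=H^{\mathrm{ev}}(X,\Q)$, and identify $K^0(X)\otimes\Q$ with $H$ by the Chern
character. The Adams operation $\Psi^m$ multiplies $e_i$ by $m^{d_i}$. Let $e^i$ be the
Poincar\'e dual basis. Then $\check e^i=e^i/\mathrm{td}(X)$ is the dual basis for the
Euler pairing.

Let $\mathcal L$ be the cotangent line at the first marked point of
$\overline{\mathcal M}_{0,2}(X,\beta)$, and let $\psi=c_1(\mathcal L)$. Define matrix
series $L(Q,z)=1+\sum_{\beta\ne0}L_\beta Q^\beta$ and
$S(Q,t)=1+\sum_{\beta\ne0}S_\beta Q^\beta$ by
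\[
L_\beta^{ij}(z)=\Big\langle\frac{e^i}{z-\psi},e_j\Big\rangle_{0,2,\beta},\qquad
S_\beta^{ij}(t)=\chi\Big(\overline{\mathcal M}_{0,2}(X,\beta),\
\cO^{\mathrm{vir}}\otimes
\frac{\mathrm{ev}_1^*\check e^i\otimes\mathrm{ev}_2^*e_j}{1-t\mathcal L}\Big).
\]
For $\tau\in H^2$, let $\partial_\tau Q^\beta=(\tau\cdot\beta)Q^\beta$. The quantum
differential equations read
\begin{equation}\label{eq:qde}
(z\partial_\tau+\tau\cup)\circ L=L\circ(z\partial_\tau+\tau\star).
\end{equation}

For two matrix series in $Q$ with coefficients in $\C((t-\zeta))$, write
$F\sim_\zeta F'$ if $F'=FV$ with $V$ invertible over $\C[[t-\zeta]][[Q]]$.

\begin{thm}[Givental--Tonita]\label{thm:GT}
The entries of $S_\beta$ are rational functions with poles only at roots of unity, and
the following hold.
\begin{enumerate}
\item Expand $S$ at $t=1$ in $z=-\log t$. The $\C[[z]][[Q]]$-span of its columns is
stable under $z\partial_{c_1}+c_1\cup$.
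\item Let $\zeta$ be a primitive $m$-th root of unity, $m>1$. Then
\[
S(Q,t)\sim_\zeta G_\zeta\,\Psi^m\,S(Q^m,t^{m^2})\,(\Psi^m)^{-1}.
\]
Here $G_\zeta$ is regular and invertible at $\zeta$. It is the Euler--Maclaurin
expansion at $\zeta$ of
\[
\prod_x\prod_{l\ge1}\frac{1-e^{-mx}t^{m^2l}}{1-e^{-x}t^l},
\]
where $x$ runs through the Chern roots of $X$.
\end{enumerate}
\end{thm}

Part 2 is the adelic characterization \cite[Section 6]{GT}, after the change of
variable that puts the root of unity back in place. See also
\cite[Theorem 2.1]{Ton18}.\footnote{The exponential formula in \cite{Ton18} corresponds
to starting the product at $l=0$. Up to a scalar, this changes $G_\zeta$ by a class
independent of $t$ which, for a large prime $m=p$, is $p$-integral with constant term
one. Such a factor can be included in $\widetilde G$ below without affecting the
argument.} It is stated there for points of the Lagrangian cone. It applies to $S$
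because the columns of $S$ span the tangent space $T$ at the point $\mathcal J(0)$, the
cone contains $(1-t)T$, and the expansion of $T$ at $t=1$ spans the tangent space of
the fake cone. Part 1 is the divisor equation for this last tangent space
\cite[Section 9]{GT}.

The Fano condition enters through the next lemma.

\begin{lem}\label{lem:weight}
The expansion at $t=1$ has the form
\[
S_\beta^{ij}=\sum_{\nu\ge0}s_{\beta,\nu}^{ij}\;z^{\nu-|\beta|-d_i+d_j},
\qquad s_{\beta,\nu}^{ij}\in\Q,
\]
and the term with $\nu=0$ is $L_\beta^{ij}(z)$.
\end{lem}

\begin{proof}
The virtual Kawasaki formula \cite{Ton14} writes $S_\beta^{ij}$ as a sum of integrals
over the components of the inertia stack. The insertions have degree at least
$n-d_i+d_j$, and a pole of order $l+1$ at $z=0$ comes with a factor $\psi^l$. The
untwisted component has virtual dimension $n-1+|\beta|$, so its contribution has the
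asserted form. It remains to show that all other components have smaller virtual
dimension.

Let $g\neq1$ be an automorphism of a stable map $f\colon(C,x_1,x_2)\to X$. The
dimension in question is the rank of the $g$-invariant part of the virtual tangent
space. The map $f$ factors through a map $f'$ on the genus zero curve
$C'=C/\langle g\rangle$. The invariant part of $R\Gamma(C,f^*T_X)$ has rank
$n+|f'_*[C']|$. By stability, $g$ is not the identity on all non-contracted components.
Since $X$ is Fano, it follows that $|f'_*[C']|<|\beta|$. So it suffices to show that the
invariant part of $\mathrm{Def}-\mathrm{Aut}$ of $(C,x_1,x_2)$ has rank at most $-1$.

Call a node of $C$, and its image in $C'$, balanced if its stabilizer acts trivially on
its smoothing parameter. A balanced node of $C'$ contributes $1$ to the rank. A
component of $C'$ contributes $s-3$, where $s$ counts its points that are special or
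branch points. Since $C'$ is a tree with two marked points, the rank is
\[
-1+\#\{\text{non-special branch points}\}-\#\{\text{unbalanced nodes}\}.
\]
The stabilizer of a component of $C$ fixes the point of that component nearest to
$x_1$. If it acts non-trivially, it fixes exactly one other point, which we call the
far point. A non-special branch point is the image of a far point.

From such a point, walk towards $x_1$ for as long as the nodes are balanced. At a
balanced node, the stabilizer also acts non-trivially on the next component, and the
node is the far point of that component. The walk cannot reach $x_1$. Otherwise the
only fixed points of $g$ would be $x_1$, the nodes passed and the starting point,
whereas $g$ fixes $x_2$. So the walk stops at an unbalanced node, and this node
determines the starting point. The rank is therefore at most $-1$.
\end{proof}

Let $C_m(t)$ be the $m$-th cyclotomic polynomial. Let $L_a(q,z)$ be the specialization
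of $L$ at $Q^\beta=a^\beta q^{|\beta|}$.

\begin{prop}\label{prop:EX}
The lattice $M_X$ satisfies (E).
\end{prop}

\begin{proof}
Put $d=|\beta|$. By Lemma \ref{lem:weight} and Theorem \ref{thm:GT}, the pole of
$S_\beta$ at a primitive $m$-th root of unity has order at most
$\lfloor d/m\rfloor+n$, and there is no pole if $m>d$. In a basis of
$K^0(X)/\mathrm{tors}$, the Taylor coefficients of $S_\beta$ at $t=0$ are integers. So
there is an integer $b\ge1$, depending only on our basis, such that
\begin{equation}\label{eq:integral}
b\,S_\beta^{ij}(t)\,(1-t)^{d+d_i-d_j}\prod_{m=2}^dC_m(t)^{\lfloor d/m\rfloor+n}
\in\Z[t].
\end{equation}
Recall that $C_m(1)=p$ if $m$ is a power of a prime $p$, and $C_m(1)=1$ for all other
$m>1$. Setting $t=1$ shows that $b\,d!\,\lcm(1,\dots,d)^nL_\beta(1)$ is integral.

After the gauge transformation $\mathrm{diag}(q^{d_i})$, the matrix of $\nabla$ has
degree one in $q$. So $L_a(q,1)$ and its Galois conjugates are entire of exponential
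type. Thus the entries of $L_a(q,1)$ are $E$-functions. By \eqref{eq:qde}, a
differential operator kills $e_j$ if and only if it kills $q^{c_1}L_a(q,1)e_j$. Now
apply Lemma \ref{lem:E}.
\end{proof}

\subsection{Removing the poles at $p$-th roots of unity}

By \eqref{eq:integral}, the prime $p$ enters the denominators of $L$ in degrees less
than $p^2$ only through the poles of $S$ at the primitive $p$-th roots of unity. We
will cancel these poles by a matrix whose leading term at $t=1$ is the Frobenius
pull-back of $L$.

\begin{prop}\label{prop:FX}
The lattice $M_X$ satisfies (F) with invertible matrices $\Phi$.
\end{prop}

\begin{proof}
Fix $k$ and put $J=3(k+n)$. Let $p$ be large in terms of $X$, $a$ and $k$. In
particular, $p\nmid b$, and the numbers $s_{\beta,\nu}^{ij}$ with $|\beta|<k$ and
$\nu\le J$ are $p$-integral. Throughout we work modulo the monomials $Q^\beta$ with
$|\beta|\ge pk$.

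\emph{Step 1: rewriting the pole.} Let $\zeta$ be a primitive $p$-th root of unity,
and use the local parameter $\lambda=-\log(t^p)$ at $\zeta$. For a scalar $g$, define a
matrix series $\sT[g]$ by
\begin{equation}\label{eq:T}
\sT[g]^{ij}=\delta_{ij}+\sum_{0<|\beta|<k}\ \sum_{\nu\ge0}
s_{\beta,\nu}^{ij}\,p^\nu\,\lambda^{\nu-|\beta|-d_i+d_j}\,g^{|\beta|}\,Q^{p\beta}.
\end{equation}
By Lemma \ref{lem:weight} we have $\Psi^pS(Q^p,t^{p^2})(\Psi^p)^{-1}=\sT[1/p]$. By part
1 of Theorem \ref{thm:GT}, the span of the columns of $\sT[1/p]$ is stable under
$p^{-1}\lambda\partial_{c_1}+c_1$. Exponentiating, we get
\begin{equation}\label{eq:flow}
\sT[1/p]\sim_\zeta e^{fc_1}\,\sT[e^{f\lambda}/p]
\qquad\text{for all }f\in\C[[\lambda]].
\end{equation}

Group the factors in the denominator of $G_\zeta$ into blocks of length $p$. The
product becomes $\prod_x\prod_{l\ge1}\rho(x+l\lambda)$, where
\[
\rho(x)=\frac{1-e^{-px}}{\prod_{l=0}^{p-1}(1-e^{-x}t^{-l})}.
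\]
The series $\rho$ is identically $1$ at $t=\zeta$. Write
$\log\rho(x)=\sum_{j\ge0}b_j(t)x^j$, so that $b_j(\zeta)=0$. Up to a scalar unit,
$G_\zeta$ is the multiplicative class whose characteristic series $\gamma$ satisfies
$\gamma(x)=\rho(x+\lambda)\gamma(x+\lambda)$.

Let $F_j$ be the polynomial of degree $j+1$ with $F_j(l)=1^j+\dots+l^j$ for all
integers $l\geq0$. Solving the difference equation, we find that $G_\zeta$ is a scalar
unit times
\begin{equation}\label{eq:G}
e^{-b_0c_1/\lambda}\,G,\qquad
G=\exp\Big(-\sum_x\sum_{j\ge1}b_j\,\lambda^jF_j(x/\lambda)\Big).
\end{equation}
Take $f=b_0/\lambda$ in \eqref{eq:flow}. Then Theorem \ref{thm:GT} gives
\begin{equation}\label{eq:pole}
S\sim_\zeta G\,\sT[g],\qquad\text{where}\quad
g=\frac{\rho(0)}p=\prod_{l=1}^{p-1}\frac1{1-t^{-l}} .
\end{equation}

\emph{Step 2: passing to rational functions.} Put
$\tilde\lambda=\sum_{j=1}^J(1-t^p)^j/j$. Define $\widetilde\sT$ and $\widetilde G$ from
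\eqref{eq:T} and \eqref{eq:G}, with $g$ as in \eqref{eq:pole}, by replacing $\lambda$
with $\tilde\lambda$ and keeping only the terms with $\nu\le J$ and $j\le J$. Their
coefficients lie in $\Q(t)$ and do not depend on $\zeta$.

At $\zeta$ we have $\widetilde G\equiv G$ modulo $\lambda^{J-n}$ and
$\widetilde\sT\equiv\sT[g]$ modulo $\lambda^{J-k-n}$. The poles of $\sT[g]$ and of
$\widetilde\sT^{-1}$ have order at most $k+n$. So \eqref{eq:pole} shows that
\[
\mathsf F=\widetilde\sT^{-1}\,\widetilde G^{-1}\,S
\]
has no pole at any primitive $p$-th root of unity.

\emph{Step 3: integrality.} Put $h=1-t$, and let $\mathfrak o$ be the local ring of
$\Z[t]$ at the ideal $(p,h)$. It is factorial, and $h$ and $C_p$ are distinct primes
in it. Let $\cW$ be the ring of matrix series $\sum V_\beta Q^\beta$ with
\[
V_\beta^{ij}\in h^{-|\beta|-d_i+d_j}\,\mathfrak o[1/C_p].
\]
We claim that the three factors of $\mathsf F$ lie in $\cW$.

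For $S$ this follows from \eqref{eq:integral}, since $C_m$ is a unit of $\mathfrak o$
for $1<m<p^2$ with $m\ne p$.

For $\widetilde\sT$, note that $\tilde\lambda/(hC_p)$ and $h^{p-1}g$ are units of
$\mathfrak o$. So $\widetilde\sT\in\cW$, and its inverse lies in $\cW$ because its
constant term is the identity.

For $\widetilde G$, we use
\[
\frac{\rho(x)}{\rho(0)}=\frac{1-e^{-px}}{p(1-e^{-x})}\ \prod_{l=1}^{p-1}
\Big(1+\frac{(1-e^{-x})\,t^{-l}}{1-t^{-l}}\Big)^{-1}.
\]
It shows that $h^jb_j\in\mathfrak o$ for $1\le j\le J$. As $b_j(\zeta)=0$, this element
is divisible by $C_p$. Thus $b_j/\tilde\lambda\in h^{-j-1}\mathfrak o$, and the
coefficient of $x^l$ in $b_j\tilde\lambda^jF_j(x/\tilde\lambda)$ lies in
$h^{-l}\mathfrak o$. Therefore $\widetilde G^{\pm1}\in\cW$, and the claim is proved.

Consider the ring homomorphism on $\cW$ that replaces $V_\beta^{ij}$ by the value of
$h^{|\beta|+d_i-d_j}V_\beta^{ij}$ at $t=1$. It introduces denominators $p$ only through
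$C_p(1)=p$. By Step 2, the polynomial $C_p$ does not occur in the denominators of
$\mathsf F$. So the image of $\mathsf F$ is $p$-integral.

The image of $S$ is $L(Q,1)$. The image of $\widetilde G$ is the cup product with a
class $\Gamma$ with constant term one. At $t=1$ we have $\tilde\lambda/h=p$ and
$h^{p-1}g=1/(p-1)!$. So the image of $\widetilde\sT$ is $L(Q',p)$, where
$Q'^\beta=Q^{p\beta}/(p-1)!^{|\beta|}$. We have proved that
\[
L(Q',p)^{-1}\,\Gamma^{-1}\,L(Q,1)
\]
is $p$-integral. Its constant term is unipotent, so its inverse is $p$-integral too.

\emph{Step 4: specialization.} Let $p$ split in the field of definition of $a$, so that
$a$ takes values in $\Z_p^\times$. By Step 3, the matrix
$L_a(q,1)^{-1}\,\Gamma\,L_{a^p}(y,p)$ is invertible over $\Z_p[q]/q^{pk}$. It remains
to replace $a^p$ by $a$.

Write $a^{p-1}=e^{p\tau}$ with $\tau\in H^2(X,\Z_p)$. By \eqref{eq:qde}, the series
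\[
V(Q,z)=L(Q,z)^{-1}\,e^\tau\,L(Qe^{z\tau},z)
\]
has no pole at $z=0$. For $|\beta|<k$, the entries of $V_\beta$ are $\Z_p$-linear
combinations of functions $z^{-l}e^{z\tau\cdot\beta'}$, with $l\geq0$ bounded in terms
of $k$ and $n$. Their Taylor series converge at $z=p$ to $p$-integral values, because
$p^m/(m+l)!\in\Z_p$ for all $m\ge0$. Also $V(0,z)=e^\tau$ is unipotent. Hence
\[
\Phi=L_a(q,1)^{-1}\,\Gamma e^{-\tau}\,L_a(y,p)
\]
is invertible over $\Z_p[q]/q^{pk}$ as well. It satisfies \eqref{eq:F} by
\eqref{eq:qde}, since $\Gamma e^{-\tau}$ commutes with $c_1\cup$.
\end{proof}

\section{Lifting mirror isomorphisms}\label{sec:lift}

We now combine the previous sections and prove the four parts of Theorem
\ref{thm:main}. As before, $X$ is a Fano manifold of dimension $n$.

\subsection{The lifting theorem}

\begin{thm}\label{thm:lift}
Let $M'$ be the lattice of a Landau--Ginzburg model or the quantum lattice of a Fano
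manifold. If a graded map $\oM_X\to\oM{}'$ is the classical limit of a formal morphism,
then it is the classical limit of a morphism $M_X\to M'$.
\end{thm}

\begin{proof}
The lattice $M=M_X^\vee\otimes M'$ satisfies (E) and (F), by Lemma \ref{lem:free} and
Propositions \ref{prop:FLG}, \ref{prop:EX} and \ref{prop:FX}. Morphisms and formal
morphisms are the flat elements of $M_0$ and of $\hM_0$. Apply Theorem \ref{thm:alg}.
\end{proof}

In the semisimple case the formal structure is well known. We recall the argument.

\begin{lem}\label{lem:formal}
Let $M$ be either $M_X$ with $QH_a(X)$ semisimple, or $M_W$ for a tame model of
dimension $n$ with non-degenerate critical points. Then $\hM$ has a basis of elements
$\epsilon_i$ of degree zero with
\[
\vartheta\epsilon_i=(qu_i-nz/2)\,\epsilon_i .
\]
The $u_i$ are the eigenvalues of $c_1\star$, respectively the critical values of $W$.
\end{lem}

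\begin{proof}
In the first case, let $\mu$ act on $H^{2d}$ by $d-n/2$. On elements of degree zero,
evaluated at $q=1$, the operator $\vartheta$ is $c_1\star-z(z\partial_z+\mu+n/2)$. In
the basis of normalized idempotents we have $\mu_{ij}=(u_j-u_i)\gamma_{ij}$, where the
$\gamma_{ij}$ are the rotation coefficients of the formal Frobenius manifold of $X$
\cite[Lecture 3]{Dub}. So the diagonal blocks of $\mu$ with respect to the eigenspaces
of $c_1\star$ vanish, even if some $u_i$ coincide. After formal block diagonalization,
each block is $u_i-z(z\partial_z+n/2+O(z))$. A further formal gauge transformation
removes the term $O(z)$.

In the second case, $\hM$ is the cohomology of the $z$-adic completion of
$\cK[q^{-1}]$. This is a direct sum over the critical points, and each summand can be
computed in formal coordinates with $W=u_i+\frac12\sum x_j^2$. It is generated by
$\epsilon_i=[dx_1\wedge\dots\wedge dx_n]$, and $qx_j^2\epsilon_i=-z\epsilon_i$ in
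cohomology.
\end{proof}

\begin{thm}\label{thm:ss}
Let $QH_a(X)$ be semisimple. Let $M'$ be a lattice of either type in Lemma
\ref{lem:formal}, for the same dimension $n$. Then every graded map
$\sigma\colon\oM_X\to\oM{}'$ commuting with $\vartheta$ is the classical limit of
exactly one morphism. If $\sigma$ is bijective at $q=1$, this morphism is an
isomorphism over $q\ne0$.
\end{thm}

\begin{proof}
In the bases of Lemma \ref{lem:formal}, the formal morphisms are the constant matrices
that connect only basis elements with equal $u_i$. The map $\sigma$ is given by such a
matrix. So it has exactly one formal lift, and by Theorem \ref{thm:lift} this lift is a
morphism. In the bases $\epsilon_i$ its determinant is constant, and it is non-zero if
$\sigma$ is bijective at $q=1$. As in the proof of Lemma \ref{lem:E}, the determinant
of the change from the $\epsilon_i$ to a homogeneous basis of the lattice is a monomial
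in $q$. Hence so is the determinant of the morphism.
\end{proof}

\begin{cor}\label{cor:ring}
Let $QH_a(X)$ be semisimple, and let $(Y,W)$ be a tame model of dimension $n$ with a
volume form $\Omega$. Let $\iota\colon QH_a(X)\to\Jac(W)$ be an algebra isomorphism
with $\iota(c_1)=W$ and $\iota(H^{2d})\Omega\subseteq F_d$ for all $d$. Then
$\gamma\mapsto\iota(\gamma)\Omega$ lifts to a unique morphism $M_X\to M_W$, and this is
an isomorphism over $q\neq0$.
\end{cor}

\begin{proof}
The critical points are non-degenerate because $\Jac(W)$ is reduced. The free graded
modules $\oM_X$ and $\oM_W$ are the Rees modules of the degree filtration and of
$F_\bullet$. So $\gamma\mapsto\iota(\gamma)\Omega$ defines a graded map between them.
It commutes with $\vartheta$ because $\iota(c_1)=W$.
\end{proof}

\subsection{Applications}

We first turn to the full K\"ahler torus. Let $\cB$ be a connected variety over $\Qb$
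that is \'etale over $\bT$. A family of models over $\cB$ is a smooth projective
morphism $Z\to\cB$ with a relative simple normal crossing divisor $D$ and a morphism
$W\colon Z\to\mathbb P^1$, such that every fibre is a model. After shrinking $\cB$,
the lattices of the fibres form a free module over $\cO_\cB[q,z]$.

For $\tau\in H^2(X)$, the vector field $\partial_\tau$ acts on this module through a
Gauss--Manin operator $\vartheta_\tau$. Locally on $Z$ it is
$z\,\mathrm{Lie}_\xi+q\,\xi(W)$, where $\xi$ is a logarithmic lift of $\partial_\tau$.
It has degree one because $\xi(W)\in\cO(P)$. On $M_X$ we put
$\vartheta_\tau=z\partial_\tau+\tau\star$. On either side these operators commute with
each other and with $\vartheta$.

\begin{cor}\label{cor:critical}
Assume that $H^{\mathrm{ev}}(X)$ is generated by $H^2(X)$ and that $QH_a(X)$ is
generically semisimple. Consider a family of tame $n$-dimensional models over $\cB$,
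with a relative volume form $\Omega$ that spans $H^0(\Omega^n(\log D))$ on each fibre.
Assume that on each fibre the critical points are non-degenerate and the critical
values, counted with multiplicity, are the eigenvalues of $c_1\star$.

Then over a dense open subset of $\cB$ there is an isomorphism
$g\colon M_X[q^{-1}]\to M_W[q^{-1}]$ that commutes with $\vartheta$ and sends $1$ to
$[\Omega]$. Locally on $\cB$, a multiple of $g$ by an invertible analytic function
commutes with all $\vartheta_\tau$ as well.
\end{cor}

\begin{proof}
On both sides, the classical limit of $\vartheta_\tau$ acts on the $i$-th idempotent
by $q\,\partial_\tau u_i$. For $W$, this is the formula for the derivative of a
critical value. For $X$, it follows from the diagonal entries of the identity
$\partial_\tau(c_1\star)=\tau\star+[\tau\star,\mu]$.

Since $H^2$ generates the quantum ring, the differentials $du_i$ are distinct. After
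shrinking $\cB$, the $u_i$ are therefore distinct at every point. Then $c_1\mapsto W$
defines an algebra isomorphism $\iota$, and $\gamma\mapsto\iota(\gamma)\Omega$
intertwines the classical limits of the $\vartheta_\tau$. Quantum products of at most
$d$ divisors span $H^{\le2d}$. Since $\Omega\in F_0$ and $\vartheta_\tau$ has degree
one, we get $\iota(H^{2d})\Omega\subseteq F_d$.

Corollary \ref{cor:ring} now gives a morphism $g$ at each $\Qb$-point of $\cB$. It is
the unique solution of a finite system of linear equations with coefficients in
$\cO_\cB$, so it is regular on a dense open subset. We have $g(1)=[\Omega]$ because
$M_W$ has no elements of negative degree.

At each point, $g_\tau=z^{-1}(\vartheta_\tau g-g\vartheta_\tau)$ is again a morphism.
As $c_1$ generates the quantum ring, the classical limit of $g_\tau$ is determined by
its value on $1$. This value lies in $(\oM_W)_0=\Qb\,\Omega$. By the uniqueness in
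Theorem \ref{thm:ss}, we get $g_\tau=\alpha(\partial_\tau)\,g$ for a one-form $\alpha$
on $\cB$. The form $\alpha$ is closed because the $\vartheta_\tau$ commute. Then
$e^{-\int\alpha}g$ commutes with all $\vartheta_\tau$.
\end{proof}

The last application does not involve a mirror. The abstract graded algebra $\oM_X$
does not come with the subspace $H^{\mathrm{ev}}(X)$ of classes independent of $q$, and
this subspace is what is needed to write down the quantum connection. In the semisimple
case it turns out to be determined by the algebra and the element $c_1$.

\begin{cor}\label{cor:AA}
Let $X$ and $X'$ be Fano manifolds of dimension $n$, with algebraic points $a$ and $a'$
of their K\"ahler tori, and let $QH_a(X)$ be semisimple. Let
$\sigma\colon\oM_X\to\oM_{X'}$ be an isomorphism of graded $\Qb[q]$-algebras with
$\sigma(c_1)=c_1$. Then $\sigma$ is the linear extension of a graded isomorphism
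$g_0\colon H^{\mathrm{ev}}(X)\to H^{\mathrm{ev}}(X')$, and $g_0L_a=L'_{a'}g_0$. In
particular, $X$ and $X'$ have isomorphic quantum connections and the same quantum
period at these parameters.
\end{cor}

\begin{proof}
Let $g$ be the lift given by Theorem \ref{thm:ss}. By \eqref{eq:qde}, the series
$C=L'_{a'}\,g\,L_a^{-1}$ satisfies $zq\partial_qC+c_1C-Cc_1=0$. Since $c_1\cup$ is
nilpotent, $C$ does not depend on $q$. So $C=g|_{q=0}=\sum_jz^jg_j$, where $g_j$ maps
$H^{2d}$ to $H^{2d-2j}$ and commutes with $c_1\cup$.

A primitive class in $H^{2d}$ is killed by $c_1^{n-2d+1}$. By the hard Lefschetz
theorem, this power is injective on $H^{2d-2j}$ for $j\ge1$. Hence $g_j=0$ for
$j\ge1$. It follows that $g=(L'_{a'})^{-1}g_0L_a=g_0+O(1/z)$. Since $g$ is polynomial
in $z$, we conclude that $g=g_0$.
\end{proof}

\begin{exa}\label{exa:cubic}
Let $X$ be a cubic threefold and let $X'$ be an intersection of two quadrics in
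$\mathbb P^5$. For both, $c_1=2h$ with $h$ the hyperplane class. The even quantum rings
are defined by the relations $h^4=27aq^2h^2$ and $h^4=16a'q^2h^2$. For $a=16$ and
$a'=27$, the map $h\mapsto h$ is a graded isomorphism. The quantum periods begin with
$1+6aq^2=1+96q^2$ and $1+4a'q^2=1+108q^2$. By the proof of Corollary \ref{cor:AA}, the
isomorphism does not lift. So without semisimplicity the formal hypothesis of Theorem
\ref{thm:lift} is a real condition.
\end{exa}

\end{document}
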